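\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}

\title{Almost all one-relator groups are residually solvable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Koch-Hyde, O'Connor and Olive showed that partially positive relators give residually solvable one-relator groups. Such relators are exponentially rare. We show that almost every relator gives a residually solvable group, and we count the exceptions. In rank $d$ their exponential growth rate is exactly $1+\sqrt{2d-3}+\sqrt{2\sqrt{2d-3}-1}$. In rank two we find the sharp stretched exponential rate at which their proportion decays. We also weaken partial positivity to a condition which characterizes residual $\Q$-solvability among torsion-free one-relator groups.
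\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a recent extension of Baumslag's theorem on positive relators \cite{Baumslag}. Throughout, $F=F_d$ is free on a finite set $X$ of size $d\geq2$, and words are reduced. A word is \emph{partially positive} if some generator occurs in it and the inverse of that generator does not.

\begin{theorem}[Koch-Hyde, O'Connor, Olive \cite{KOO}]\label{thm:KOO}
If $w\in F$ is partially positive, then $F/\nc w$ is residually solvable. That is, its derived series has trivial intersection.
\end{theorem}

Partially positive words have exponential growth rate $d-1+\sqrt{d^2-2d+2}$ \cite{KOO}, against $2d-1$ for all words. So the theorem reaches an exponentially small share of relators, and one would like to know the true share.

\begin{definition}
For a property $P$ of groups, $\PP_d^n(P)$ is the proportion of words $w\in F_d$ with $|w|\leq n$ for which $F_d/\nc w$ has $P$.
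\end{definition}

\begin{question}[\cite{KDB}, \cite{KOO}]\label{q:prob}
How does $\PP_d^n(\text{residually solvable})$ behave as $n\to\infty$? Does it tend to $1$?
\end{question}

Much is known up to finite index. For $d\geq3$, Sapir and \v Spakulov\'a \cite{SS} showed that almost every one-relator group is virtually residually $p$ for large primes $p$. For $d=2$, almost every one is virtually free-by-cyclic \cite{KKW}, while the probability of fibering without passing to a subgroup stays away from both $0$ and $1$ \cite{DT}. These results leave Question~\ref{q:prob} open, because residual solvability does not pass from a finite index subgroup to the whole group.

In another direction, Linton \cite{Linton} characterized the one-relator groups with the stronger property of residual $\Q$-solvability. His theorem underlies both \cite{KOO} and this paper. His conjectured analogue for the ordinary derived series is false, by work of Bartholdi, Bridson, Mikhailov and Nicholson \cite{BBMN}.

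We answer Question~\ref{q:prob} in every rank, with matching upper and lower bounds. Put
\[
\alpha_d=1+\sqrt{2d-3}+\sqrt{2\sqrt{2d-3}-1},\qquad
\beta=\tfrac12(3\pi^2)^{1/3},\qquad
\Psi(n)=n^{1/3}(\log n)^{2/3}.
\]

\begin{theorem}[Main result]\label{thm:main}
For every $d\geq2$ we have $\PP_d^n(\text{residually solvable})\to1$. More precisely,
\[
1-\PP_d^n(\text{residually solvable})=
\begin{cases}
\exp\bigl(-(\beta+o(1))\Psi(n)\bigr) & \text{if } d=2,\\[2pt]
\bigl(\frac{\alpha_d}{2d-1}+o(1)\bigr)^n & \text{if } d\geq3.
\end{cases}
\]
\end{theorem}

Here $\alpha_2=3$, and $\sqrt{2d-1}<\alpha_d<2d-1$ for $d\geq3$. As $d$ grows, $\alpha_d\sim\sqrt{2d}$.

\section{Methods}

We will prove the main result for three properties at once.

\begin{definition}
Let $G^{(0)}_\Q=G$, and let $G^{(i+1)}_\Q$ be the kernel of $G^{(i)}_\Q\to H_1(G^{(i)}_\Q;\Q)$. The group $G$ is \emph{$\Q$-solvable} if some $G^{(i)}_\Q$ is trivial, and \emph{residually $\Q$-solvable} if $\bigcap_iG^{(i)}_\Q$ is trivial. It is \emph{free-by-solvable} if it has a free normal subgroup with solvable quotient.
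\end{definition}

\begin{theorem}\label{thm:real}
Let $P$ be residual solvability, free-by-solvability or residual $\Q$-solvability. For $d\geq2$, the number of words $w\in F_d$ with $|w|\leq n$ for which $F_d/\nc w$ fails $P$ is $(\alpha_d+o(1))^n$. For $d=2$ it is $3^n\exp(-(\beta+o(1))\Psi(n))$.
\end{theorem}

We also extend Theorem~\ref{thm:KOO} for individual relators. A \emph{right order} on a group is a total order invariant under right multiplication. A residually $\Q$-solvable group has one: order each torsion-free abelian group $G^{(i)}_\Q/G^{(i+1)}_\Q$, and give each element the sign of its first non-trivial image.

\begin{definition}
Let $w$ be cyclically reduced and involve the generator $a$. Let $\varphi$ be a homomorphism from $F/\nc w$ to a right ordered $\Q$-solvable group $Q$. An occurrence $w=uav$ has \emph{height} $\varphi(u)$, and an occurrence $w=ua^{-1}v$ has height $\varphi(ua^{-1})$. We call $w$ \emph{extremally definite} if, for some such choice, the occurrences of $a^{\pm1}$ of greatest height all have one sign, and those of least height all have one sign.
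\end{definition}

\begin{theorem}\label{thm:criterion}
Let $w\neq1$ be cyclically reduced.
\begin{itemize}
\item If $w$ is not a proper power, then $F/\nc w$ is residually $\Q$-solvable if and only if $w$ is extremally definite.
\item If $w$ is extremally definite, then $F/\nc w$ is free-by-solvable.
\end{itemize}
\end{theorem}

Taking $Q$ trivial gives Theorem~\ref{thm:KOO}, in the strong form proved in \cite[\S2]{KOO}. Taking $Q=\Z$ already covers words such as $a^2b^3a^{-2}b^{-3}$, which lies in $[F,F]$ and so is not automorphic to a partially positive word.

Both theorems start from the following results.

\begin{theorem}[Linton {\cite[Thm.~1.1, Cor.~1.2, Lem.~4.2]{Linton}}]\label{thm:Linton}
Let $G=F/\nc w$.
\begin{enumerate}
\item There are $r\in F$ with $|r|\leq|w|$ and $k\geq1$ such that $w\in r^k[\nc r,\nc r]$ and $F/\nc r$ is the maximal residually $\Q$-solvable quotient of $G$.
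\item If $G$ is residually $\Q$-solvable, then $F/\nc{w^j}$ is free-by-solvable for all $j\geq1$.
\end{enumerate}
\end{theorem}

For $j\geq2$, part (2) is extracted from Linton's proof in \cite[\S2]{KOO}. Free-by-solvable groups are residually solvable, so the three properties in Theorem~\ref{thm:real} are listed from weakest to strongest.

\begin{theorem}[Magnus \cite{Magnus}, Weinbaum \cite{Weinbaum}]\label{thm:classical}
Let $r\neq1$ be cyclically reduced.
\begin{enumerate}
\item (Freiheitssatz) Each non-trivial element of $\nc r$ involves every generator which $r$ involves.
\item If $\nc w=\nc r$, then $w$ is conjugate to $r^{\pm1}$.
\item No proper non-empty subword of $r$ lies in $\nc r$.
\end{enumerate}
\end{theorem}

For $H=F/N$, let $A_H$ be the operator $\sum_{a\in X}(a+a^{-1})$ on $\ell^2(H)$. Write $q=2d-1$.

\begin{theorem}[Kesten \cite{Kesten}, Grigorchuk \cite{Grigorchuk}, Cohen \cite{Cohen}]\label{thm:cogrowth}
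We have $\|A_F\|=2\sqrt q$. Dividing $H$ by an abelian normal subgroup does not change $\|A_H\|$. If $N\neq1$ contains $c(m)$ words of length $m$, then $\alpha=\limsup c(m)^{1/m}$ is the larger solution of $\alpha+q/\alpha=\|A_H\|$.
\end{theorem}

The number $\alpha_d$ is the larger solution of $\alpha+q/\alpha=2+2\sqrt{2d-3}$.

We use Fox derivatives in their geometric form. The Cayley graph of $H=F/N$ has an $a$-edge from $g$ to $ga$ for all $g\in H$ and $a\in X$, and we identify this edge with $g$. Loops and multiple edges are allowed. The \emph{flow} of a word is the $1$-chain carried by its path from $1$. The flow vanishes exactly when the word lies in $[N,N]$.

The main difficulty is that Theorem~\ref{thm:Linton} allows exponentially many words $r$, which is too many for a union bound. Following Magnus, call $r$ a \emph{root} of $s$ if $s\in\nc r$. The new ingredient is that roots are scarce. We prove this in Section~\ref{sec:roots}, independently of Section~\ref{sec:results}.

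\begin{theorem}\label{thm:roots}
A non-trivial word $s\in F_d$ with $|s|\leq n$ has at most $e^{o(n)}$ cyclically reduced roots of length at most $n$, uniformly in $s$.
\end{theorem}

\section{Results}\label{sec:results}

Call $w$ \emph{bad} if it is non-trivial, cyclically reduced and not a proper power, and $F/\nc w$ is not residually $\Q$-solvable.

\begin{lemma}\label{lem:witness}
Let $w$ be bad, let $H$ be the maximal residually $\Q$-solvable quotient of $F/\nc w$, and let $T$ be the subgraph of the Cayley graph of $H$ traced by $w$. Then $H=F/\nc r$ for a cyclically reduced $r\neq1$ with $|r|\leq|w|$. The flow of $w$ is a positive multiple of a simple cycle $\rho\subseteq T$ labeled $r$. Moreover, $T$ contains a simple cycle other than $\rho$.
\end{lemma}
\begin{proof}
Take the cyclic reduction $r$ of the word in Theorem~\ref{thm:Linton}(1). The flow of $w$ is $k$ times a loop $\rho$ labeled $r$, which is simple by Theorem~\ref{thm:classical}(3). The graph $T$ is connected and has no vertex of degree one. If $\rho$ were its only simple cycle, then $T=\rho$ and $w$ would be a rotation of $r^k$. This forces $k=1$ and $H=F/\nc w$, so $w$ would not be bad.
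\end{proof}

\begin{notation}
For a bad word $w$, we keep the meanings of $H$, $T$, $r$ and $\rho$ from Lemma~\ref{lem:witness}.
\end{notation}

If $\varphi$ maps $H$ to a right ordered group, then $H$ has a right order for which $\varphi$ is non-decreasing: break ties using a right order on $\ker\varphi$. The next lemma is an ordered version of the unique product argument in \cite{Linton}.

\begin{lemma}\label{lem:extreme}
Fix a right order on $H$, and suppose the set $E$ of $a$-edges of $\rho$ is non-empty. Let $\sigma$ be a simple cycle in the Cayley graph. Then there are $g_-\leq g_+$ in $H$ and $a$-edges $e_-,e_+$ of $\sigma$ with
\[
e_-\leq g_-\min E,\qquad e_+\geq g_+\max E.
\]
If $\sigma\neq\rho$ as subgraphs, then $g_-<1$ or $g_+>1$.
\end{lemma}
\begin{proof}
The translates of $\rho$ span the $1$-cycles, so $\sigma=\sum_{g\in A}n_g\,g\rho$ with $A$ finite and all $n_g\neq0$. Let $g_+=\max A$ and $e_+=\max(g_+E)$. For $g<g_+$ and $e\in E$ we have $ge<g_+e\leq e_+$. So $e_+$ appears in only one term of the sum, and it lies in $\sigma$. Define $g_-$ and $e_-$ symmetrically. If $\sigma\neq\rho$, then $A\neq\{1\}$.
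\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Suppose that $w$ is both bad and extremally definite. The map $\varphi$ factors through $H$. Order $H$ so that $\varphi$ is non-decreasing. Then $w$ crosses the greatest $a$-edge of $T$ in only one direction. This edge has non-zero flow, so it is $\max E$. Likewise the least $a$-edge of $T$ is $\min E$. But Lemma~\ref{lem:extreme}, applied to a second cycle of $T$, gives an $a$-edge of $T$ above $\max E$ or below $\min E$. This is a contradiction.

Conversely, let $G=F/\nc w$ be residually $\Q$-solvable. The proper prefixes of $w$ are distinct in $G$ by Theorem~\ref{thm:classical}(3), hence in some $Q=G/G^{(i)}_\Q$. There $w$ traces a simple cycle, so distinct occurrences of $a^{\pm1}$ have distinct heights. Thus $w$ is extremally definite.

Finally, let $w=v^j$ be extremally definite, with $v$ not a proper power. Since $Q$ is torsion-free, $\varphi(v)=1$. So $v$ is extremally definite, and Theorem~\ref{thm:Linton}(2) applies.
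\end{proof}

We turn to counting. Call a bad word of length $n$ \emph{thin} if $T$ has a cycle of length at most $n^{1/4}$, and \emph{wide} otherwise.

\begin{lemma}\label{lem:wide}
There are at most $q^{n/2}e^{o(n)}$ wide words of length $n$.
\end{lemma}
\begin{proof}
We first bound the first Betti number $b$ of $T$. A graph with at most $n$ vertices, all of degree at least three, has a cycle of length $O(\log n)$. By pruning leaves and suppressing vertices of degree two, we see that any subgraph of $T$ other than a forest has a cycle whose deletion lowers the Betti number by $O(\log n)$. Each such deletion removes more than $n^{1/4}$ edges. Hence $b=O(n^{3/4}\log n)$. The branch vertices divide $T$ into at most $3b$ arcs.

There is a simple cycle $\sigma\subseteq T$ using at most half the edges of $\rho$. Indeed, a second cycle either meets $\rho$ in at most one vertex, or contains a path outside $\rho$ joining two vertices of $\rho$. In the latter case, close that path along the shorter side of $\rho$.

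There are $n^{O(b)}=e^{o(n)}$ choices for the unlabeled graph $T$ with its based oriented cycles $\rho$ and $\sigma$. A reduced path in $T$ of length at most $n^{1/4}/2$ is determined by its endpoints. So there are $n^{O(n^{3/4})}=e^{o(n)}$ choices for the route of $w$ in $T$.

It remains to choose the labels. Each edge outside $\rho$ has zero flow, so $w$ crosses it at least twice. Thus $(T\setminus\rho)\cup\sigma$ has at most $(n-|r|)/2+|r|/2=n/2$ edges. Arcs carry reduced words, so this subgraph has at most $2^{3b}q^{n/2}$ labelings. The label $r$ of $\rho$ is a root of the label of $\sigma$, which leaves $e^{o(n)}$ choices by Theorem~\ref{thm:roots}.
\end{proof}

\begin{lemma}\label{lem:thin}
There are at most $\alpha_d^ne^{o(n)}$ thin words of length $n$.
\end{lemma}
\begin{proof}
Here $r$ is a root of one of the $e^{o(n)}$ non-trivial words of length at most $n^{1/4}$. By Theorem~\ref{thm:roots} there are $e^{o(n)}$ choices for $r$. Fix one. If we omit a generator occurring in $r$, the others freely generate a subgroup of $H$, by the Freiheitssatz. Hence $\|A_H\|\leq2+2\sqrt{2d-3}$.

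The sum of all words of length $n$ acts on $\ell^2(H)$ as $p_n(A_H)$, where
\[
\sum_{n\geq0}p_n(\lambda)z^n=\frac{1-z^2}{1-\lambda z+qz^2}.
\]
For real $\lambda$ with $|\lambda|\leq2+2\sqrt{2d-3}$, both roots of $\xi^2-\lambda\xi+q$ have modulus at most $\alpha_d$. So $|p_n(\lambda)|\leq2(n+1)\alpha_d^n$. The number of words of length $n$ in $\nc r$ is $\langle p_n(A_H)\delta_1,\delta_1\rangle$, which obeys the same bound.
\end{proof}

For the lower bounds, fix $a\in X$ and put $K=[\nc a,\nc a]$. Let $c(m)$ be the number of words of length $m$ in $K$.

\begin{lemma}\label{lem:lower}
For each $m<n$, at least $c(m)-O(q^{n/2})$ words of length at most $n$ give groups which are not residually solvable. Also
\begin{equation}\label{eq:super}
c(m+m'+2)\geq c(m)c(m')\qquad(m,m'\geq1),
\end{equation}
and $\max_{m<n}c(m)=(\alpha_d+o(1))^n$.
\end{lemma}
\begin{proof}
If $w\in aK$, then $\nc a/\nc w$ is perfect. By Theorem~\ref{thm:classical}(2) it is non-trivial unless $w$ is conjugate to $a$. Only $O(q^{n/2})$ conjugates of $a$ have length at most $n$, which gives the first claim.

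Given non-trivial $u,v\in K$, at most three letters $y$ cause cancellation in $uyvy^{-1}$. This proves \eqref{eq:super}. By Theorem~\ref{thm:cogrowth}, $\|A_{F/K}\|=\|A_{F/\nc a}\|=2+2\sqrt{2d-3}$, so $\limsup c(m)^{1/m}=\alpha_d$. The last claim follows since $c(j(m+2)-2)\geq c(m)^j$.
\end{proof}

In the next two lemmas $F=F(a,b)$, and we write $\Psi$ for $\Psi(n)$. The scale $\Psi$ is familiar from return probabilities on $\Z\wr\Z$ \cite{PSC}, and our estimates are of Donsker--Varadhan type \cite{DV}. We give proofs because we need uniformity over homomorphisms to $\Z$. The constant comes from
\begin{equation}\label{eq:min}
\min_{y>0}\Bigl(\frac{\pi^2n}{2y^2}+\frac y3\log n\Bigr)=\beta\Psi,
\quad\text{attained at } y=\Bigl(\frac{3\pi^2n}{\log n}\Bigr)^{1/3}.
\end{equation}

Let $S_t$ be the random walk on $F$ whose steps are $1$ with probability $1/2$ and each letter with probability $1/8$. Given its length, $S_t$ is uniformly distributed. The length is a reflected walk with drift $1/4$, so $|S_t|=t/4+O(t^{3/4})$ outside an event of probability $O(e^{-\sqrt t})$. Given a homomorphism $\phi:F\to\Z$, let $f_v(i)$ be the flow of $v$ along the $a$-edge at $i\in\Z$.

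\begin{lemma}\label{lem:lower2}
If $d=2$, then $\max_{m<n}c(m)\geq3^n\exp(-(\beta+o(1))\Psi)$.
\end{lemma}
\begin{proof}
Let $\phi(a)=0$ and $\phi(b)=1$. The coset $vK$ is determined by $\phi(v)$ and $f_v$. Let $y$ be an odd integer asymptotic to the minimizer in \eqref{eq:min}, and let $I$ consist of the $y$ integers nearest $0$. Let $\Omega\subseteq F/K$ be the set where $\phi(v)\in I$, the function $f_v$ is supported in $I$, and $\sum_if_v(i)^2\leq4n$. Counting lattice points in a ball gives $|\Omega|\leq y(Cn/y)^{y/2}$ for a constant $C$.

The eigenfunction $\cos(\pi i/(y+1))$ shows that $\phi(S_t)\in I$ for all $t\leq2n$ with probability at least $(\frac34+\frac14\cos\frac\pi{y+1})^{2n}$. Conditional on everything except the signs of the $a$-steps, $\sum_if_{S_{2n}}(i)^2$ has mean at most $2n$. So it is at most $4n$ with probability at least $1/2$. By symmetry of the walk and Cauchy--Schwarz,
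\[
\PP(S_{4n}\in K)\geq\frac{\PP(S_{2n}K\in\Omega)^2}{|\Omega|}
\geq\exp\Bigl(-\frac{\pi^2n}{2y^2}-\frac y3\log n-o(\Psi)\Bigr).
\]
Hence some $m=n+O(n^{3/4})$ satisfies $c(m)\geq3^m\exp(-(\beta+o(1))\Psi(m))$.

Choose such lengths greedily, so that $\sum(m_i+2)$ lies between $n-O(1)$ and $n$, with $m_1=n-O(n^{3/4})$ and $m_{i+1}=O(m_i^{3/4})$. Then $\sum_{i\geq2}\Psi(m_i)=o(\Psi)$, and \eqref{eq:super} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:thin2}
If $d=2$, there are at most $3^n\exp(-(\beta-o(1))\Psi)$ thin words of length $n$.
\end{lemma}
\begin{proof}
Let $w$ be thin. Some non-zero $\phi:F\to\Z$ with $|\phi(a)|,|\phi(b)|\leq n$ kills $r$. By symmetry assume $p:=\phi(b)\geq|\phi(a)|$. Order $H$ so that $\phi$ is non-decreasing. If $\rho$ has $a$-edges, Lemma~\ref{lem:extreme} applied to a shortest cycle of $T$ gives
\[
\phi(\max E)-\phi(\min E)\leq\phi(e_+)-\phi(e_-)\leq n^{1/4}p.
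\]
In any case $f_w$ is supported in an integer interval $I\subseteq[-n^2,n^2]$ of length at most $n^{1/4}p$.

There are polynomially many pairs $(\phi,I)$. The length of $S_t$ changes by at most one at each step, so some $t=4n+O(n^{3/4})$ has $\PP(|S_t|=n)\geq1/n$. It therefore suffices to show, uniformly in $(\phi,I)$, that
\begin{equation}\label{eq:goal}
\PP(f_{S_t}\text{ is supported in }I)\leq\exp(-(\beta-o(1))\Psi).
\end{equation}

\emph{Step 1: commutators must cancel.}
Group the steps in fours. Call a group \emph{marked} if it spells $aba^{-1}b^{-1}$ or its inverse, which has probability $2^{-11}$. Condition on which groups are marked and on all other steps. Let $N_i$ be the number of marked groups starting where $\phi=i$. Together they add $Z_i(\delta_i-\delta_{i+p})$ to $f_{S_t}$, where the $Z_i$ are independent and $Z_i$ is a sum of $N_i$ random signs.

Suppose two outcomes both have $f_{S_t}$ supported in $I$. Their difference $Z'$ is finitely supported and satisfies $Z'_i=Z'_{i-p}$ for $i\notin I$. So $Z'$ vanishes outside $I$. Thus the event in \eqref{eq:goal} prescribes $Z_i$ for every $i\notin I$, and its conditional probability is at most $\prod_{i\notin I}(1+N_i)^{-1/2}$.

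Let $D=\lceil n^{1/3}\rceil$, and call $\lfloor i/p\rfloor\bmod D$ the \emph{class} of $i$. Let $J$ consist of the $O(n^{1/4})$ classes meeting $I$, together with the classes in which at least $n^{2/3}/\log n$ marked groups start. Since $\prod(1+N_i)\geq\sum N_i$ within each class, the product above is at most $n^{-|J|/3}e^{o(\Psi)}$. At most $2n/\log n$ marked groups start outside $J$. For a fixed set $J$ of classes, let $\pi_J$ be the probability of this last event. There are $2^D=e^{o(\Psi)}$ sets $J$, so it suffices to bound each $n^{-|J|/3}\pi_J$ by the right side of \eqref{eq:goal}.

Put $Y=(n/\log n)^{1/3}$, so that $\Psi=Y\log n=n/Y^2$. Since $\beta<5/3$, we may assume $|J|\leq5Y$. Fix $\eta>0$ and let $y=|J|+\lceil\eta Y\rceil$. We will show that
\begin{equation}\label{eq:piJ}
\pi_J\leq\exp\bigl(-\pi^2n/(2y^2)+o(\Psi)\bigr).
\end{equation}
By \eqref{eq:min} this gives $n^{-|J|/3}\pi_J\leq\exp(-(\beta-\eta-o(1))\Psi)$, and $\eta$ is arbitrary.

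\emph{Step 2: the cost of staying in $J$.}
Let $\mathcal P$ be the transition matrix of $\phi(S_t)$ on $\Z/pD\Z$. Its spectrum lies in $[0,1]$. Let $\chi$ be multiplication by the indicator of the points whose class is outside $J$. Put
\[
\theta=\sqrt{\log n}/Y^2,\qquad\tau=2^{-11}(1-e^{-\theta}),\qquad\mathcal T=\mathcal P^4-\tau\chi.
\]
The matrix $\mathcal T$ is symmetric with non-negative entries. It gives weight $e^{-\theta}$ to each marked group starting outside $J$. By Markov's inequality,
\[
\pi_J\leq e^{2\theta n/\log n}\sqrt{pD}\,\|\mathcal T\|^{\lfloor t/4\rfloor}=e^{o(\Psi)}\|\mathcal T\|^{\lfloor t/4\rfloor}.
\]
So \eqref{eq:piJ} follows once $1-\|\mathcal T\|\geq(1-o(1))\pi^2/(2y^2)$.

Let $f\geq0$ be a unit eigenvector for the eigenvalue $\|\mathcal T\|$. Then
\[
1-\|\mathcal T\|=\langle(1-\mathcal P^4)f,f\rangle+\tau\|\chi f\|^2.
\]
We may assume this is at most $\pi^2/(2y^2)$, and then $\|\chi f\|=o(1)$. Put $h=\mathcal P^2f$. For $\lambda\in[0,1]$, both $(1-\lambda^2)^2$ and $4\lambda^4(1-\lambda)$ are at most $1-\lambda^4$. Hence $\|f-h\|=o(1)$ and
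\[
1-\|\mathcal T\|\geq4\langle(1-\mathcal P)h,h\rangle\geq\tfrac12\sum_i(h(i+p)-h(i))^2.
\]

Each orbit of $i\mapsto i+p$ is a cycle of $D>y$ points, one from each class. On such a cycle let $c$ be the $y$th largest value of $h$, and put $h'=\max(h-c,0)$. At least $\eta Y$ points of the cycle outside $J$ have $h\geq c$. Summing over the cycles gives $\|h-h'\|^2\leq(1+5/\eta)\|\chi h\|^2=o(1)$, so $\|h'\|=1-o(1)$. On each cycle $h'$ is supported on fewer than $y$ points. The least Dirichlet eigenvalue of a path therefore gives
\[
\sum_i(h(i+p)-h(i))^2\geq\sum_i(h'(i+p)-h'(i))^2\geq\Bigl(2-2\cos\frac\pi y\Bigr)\|h'\|^2=(1-o(1))\frac{\pi^2}{y^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:real} and~\ref{thm:main}]
The lower bounds are Lemmas~\ref{lem:lower} and~\ref{lem:lower2}. For the upper bounds, a cyclically reduced word of length $m$ whose group fails $P$ is a proper power, wide or thin. There are $O(mq^{m/2})$ proper powers, and Lemmas~\ref{lem:wide}, \ref{lem:thin} and~\ref{lem:thin2} count the rest. Each is the cyclic reduction of $O(q^{(n-m)/2})$ words of length at most $n$. Now sum over $m\leq n$, using $\alpha_d>\sqrt q$. In rank two the terms with $m<n-\sqrt n$ total $O(3^{n-\sqrt n/2})$, and the other terms have $\Psi(m)\sim\Psi(n)$.
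\end{proof}

\section{Magnus's root problem}\label{sec:roots}

Magnus \cite{Magnus} asked for a description of the roots of a given word. To count them we prove a Freiheitssatz in which a long subword takes the place of a generator.

\begin{proposition}\label{prop:subword}
Let $k,L\geq1$ and $M(k)=2^{14}k^2k!$. Let
\[
r=U^{\epsilon_1}g_1\cdots U^{\epsilon_k}g_k\qquad(\epsilon_i=\pm1)
\]
be cyclically reduced as written and not a proper power, with $|U|\geq M(k)L$. Suppose that the subwords of length $L$ at all positions of $U$ and $U^{-1}$ are pairwise distinct, and that none occurs in any $g_i$. Then every non-trivial $s\in\nc r$ contains one of these subwords.
\end{proposition}

The proof counts sign changes against an Euler characteristic, an idea of Duncan and Howie \cite{DH}. The orders we use are a form of the stackings of Louder and Wilton \cite{LW}; see \cite{CL} for a relative version. We need to use many of these orders at once.

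Let $\Phi=F*\langle x\rangle$ and $r'=x^{\epsilon_1}g_1\cdots x^{\epsilon_k}g_k$. This word is cyclically reduced and not a proper power. A \emph{line} is a translate of the axis of $r'$ in the Cayley tree of $\Phi$. An \emph{order} will mean a $\Phi$-invariant total order on the set of lines. The following lemma supplies orders by a tower argument in the manner of Howie \cite{Howie}.

\begin{lemma}\label{lem:order}
Let $\Lambda$ be a line and let $u_1,u_2\in F$ be non-commuting. Then some order satisfies $u_2\Lambda<\Lambda<u_1\Lambda$.
\end{lemma}
\begin{proof}
Given a finite subset $S$ of a subgroup $B_0\leq\Phi$, let $B_{j+1}$ be the kernel of $B_j\to H_1(B_j;\Q)/\operatorname{span}S$. We claim that if $v\in\bigcap_jB_j$, then $S\cup\{v\}$ lies in a subgroup of rank at most $|S|$.

Let $\Gamma_j$ be the union of the based loops labeled by $S\cup\{v\}$ in the Schreier graph of $B_j$. These graphs have bounded size, so one of the surjections $\Gamma_{j+1}\to\Gamma_j$ is an isomorphism. Then $\pi_1\Gamma_j\leq B_{j+1}$. As $H_1(\Gamma_j;\Q)$ injects into $H_1(B_j;\Q)$, its dimension is at most $|S|$. This proves the claim.

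The stabilizer of $\Lambda$ is generated by a conjugate $t$ of $r'$. If a subgroup $A$ contains $t,u_1,u_2$, then $A\cap F$ is a non-abelian proper free factor of $A$, by the Kurosh theorem. So $A$ has rank at least three. Thus the series with $B_0=\Phi$ and $S=\{t,u_1\}$ eventually omits $u_2$. From that point continue with $S=\{t\}$. The resulting series has intersection $\langle t\rangle$, so it omits $u_1$ at a later stage.

Order the torsion-free abelian factors of the series so that $u_2$ is negative and $u_1$ is positive. Declare $g\Lambda<h\Lambda$ when the first non-trivial image of $g^{-1}h$ is positive.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:subword}]
For $v\in F$, let $\mu(v)$ be the greatest length of a common subword of $v$ and $U^{\pm1}$. Then $\mu(vv')\leq\mu(v)+\mu(v')$ and $\mu(g_i^{\pm1})<L$. Suppose that $1\neq s\in\nc r$ and $\mu(s)<L$.

\emph{Step 1: a picture.}
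The word $s$ lies in the normal closure of $r'$ and $x^{-1}U$ in $\Phi$. The dual of a van Kampen diagram \cite[Ch.~V]{LS} is then a picture on the sphere. It has one disc labeled $s$, further discs labeled $r'^{\pm1}$ or $(x^{-1}U)^{\pm1}$, and disjoint arcs joining the letters in inverse pairs. Take a picture with the fewest discs. Then it has no \emph{dipole}, that is, no arc joining corresponding letters of two mutually inverse relator discs.

Let $\Pi$ be the plane graph, possibly disconnected, whose vertices are the relator discs and whose edges are the $x$-arcs. Call the discs labeled $(x^{-1}U)^{\pm1}$ \emph{leaves}, and let $m$ be their number. By the Freiheitssatz, $m\geq1$.

The boundary circles of the complementary regions of $\Pi$ pass through \emph{corners} of vertices. The corner of a leaf is labeled $U^{\pm1}$. Any other corner has one of $2k$ \emph{types} $\kappa=(i,\pm)$, with label $g(\kappa)=g_i^{\pm1}$. Call a region \emph{special} if it touches a leaf or contains the $s$-disc. There are at most $m+1$ special regions. A non-special disc region has trivial boundary label in $F$.

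\emph{Step 2: special regions have few switches.}
Fix an order. The lines through the edge from $1$ to $x$ correspond to the $k$ occurrences of $x^{\pm1}$ in $r'$, so the order ranks these occurrences. An edge of $\Pi$ which does not end at a leaf joins two different occurrences, since there is no dipole. Direct it from the lower to the higher. Direct the edges at leaves arbitrarily, once and for all. As the order varies we obtain at most $k!$ orientations of $\Pi$.

Let $\Lambda(\kappa)$ be the line on which the segment from $1$ to $g(\kappa)$ is a corner of type $\kappa$. Suppose type $\kappa'$ follows type $\kappa$ along the boundary of a region. Then $\Lambda(\kappa)$ and $g(\kappa)\Lambda(\kappa')$ share the $x$-edge which corresponds to the edge of $\Pi$ between these corners. That edge of $\Pi$ points forward exactly when $\Lambda(\kappa)<g(\kappa)\Lambda(\kappa')$. Consequently, if a closed sequence of transitions $\kappa_1\to\cdots\to\kappa_j\to\kappa_1$ points forward throughout, then its label $u=g(\kappa_1)\cdots g(\kappa_j)$ satisfies
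\begin{equation}\label{eq:mono}
\Lambda(\kappa_1)<u\Lambda(\kappa_1).
\end{equation}
The reverse inequality holds if it points backward throughout.

Call a corner a \emph{switch} if the edges on either side of it both enter or both leave its vertex. Let $\operatorname{sw}(R)$ count the switches in a region $R$, and let $\operatorname{ns}(v)$ count the non-switch corners at a vertex $v$. There are twice as many corners as edges, so Euler's formula reads
\[
\sum_v\bigl(1-\tfrac12\operatorname{ns}(v)\bigr)+\sum_R\bigl(\chi(R)-\tfrac12\operatorname{sw}(R)\bigr)=2.
\]
At most $2m$ vertices are leaves or neighbors of leaves. Every other vertex has an incoming and an outgoing edge, so it contributes at most $0$. A non-special disc region has at least two switches, by \eqref{eq:mono}. So every non-special region contributes at most $0$. If $R$ has $b(R)$ boundary circles then $\chi(R)=2-b(R)$, and we obtain
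\begin{equation}\label{eq:switch}
\sum_{R\text{ special}}\bigl(b(R)+\tfrac12\operatorname{sw}(R)\bigr)\leq4m.
\end{equation}

In the special regions, designate as \emph{cut corners} all corners which are switches for some order, all corners beside an edge ending at a leaf, and one arbitrary corner on each boundary circle. By \eqref{eq:switch} there are at most $8k!m+3m+4m\leq15k!m$ of them. A \emph{run} is a maximal sequence of consecutive uncut corners. For each order, the edges within a run all point the same way.

\emph{Step 3: the label $v$ of a run has $\mu(v)\leq36k^2L$.}
Consider a part of the run which leads from a type $\kappa$ back to $\kappa$, with label $u\neq1$. Its transitions form a strongly connected directed graph on at most $2k$ types. For each order, the labels of all non-empty closed walks at $\kappa$ in this graph move $\Lambda(\kappa)$ in the same direction, by \eqref{eq:mono}. By Lemma~\ref{lem:order}, these labels commute.

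The group they generate is generated by labels of closed walks of length at most $4k$. To see this, choose shortest walks $\gamma_\nu$ from $\kappa$ to each type $\nu$, and $\delta_\nu$ back. For a transition $e:\nu\to\nu'$ we have $\gamma_\nu e\gamma_{\nu'}^{-1}=(\gamma_\nu e\delta_{\nu'})(\gamma_{\nu'}\delta_{\nu'})^{-1}$.

So $u$ commutes with some $h\neq1$ with $\mu(h)\leq4kL$. Write $h=cz^ic^{-1}$ and $u=cz^jc^{-1}$ without cancellation, where $z$ is cyclically reduced. Then $\mu(c),\mu(z)\leq4kL$. A common subword of $z^j$ and $U^{\pm1}$ is shorter than $|z|+L$, as otherwise it would repeat a subword of length $L$. Hence $\mu(z^j)\leq2\mu(z)+L$, and $\mu(u)\leq17kL$.

Now read the whole run as follows. From the current corner go to the last corner of the same type, cross that corner, and repeat. This writes $v$ as a product of at most $2k$ factors $u\,g(\kappa)$, with each $u$ trivial or as above. Thus $\mu(v)\leq2k(17kL+L)\leq36k^2L$.

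\emph{Step 4: a dipole.}
If two adjacent letters in a run cancel and are not already joined, join them to each other and splice together their former arcs. This changes neither $\Pi$ nor the discs, so the picture is still minimal. Repeat, ignoring the joined pairs, until every run carries its reduced label.

Call the cut corners, the runs and the word $s$ \emph{blocks}. Each carries a reduced word, and their number is $B\leq31k!m$. Mark a \emph{junction} at the end of each block. Let $\Sigma$ be the disjoint union of the special regions, with the $s$-disc removed. Cut $\Sigma$ along the remaining arcs. A \emph{gap} is an interval of $\partial\Sigma$ between consecutive arc ends. If a piece $P$ has $\gamma(P)$ gaps, then
\[
\sum_P\bigl(\tfrac12\gamma(P)-\chi(P)\bigr)=-\chi(\Sigma)\leq B.
\]
A disc with at most one gap contains a junction, because blocks are reduced. So these discs contribute at least $-B$ in total. Discs with two gaps contribute $0$. Every other piece contributes at least $\gamma(P)/6$, so those pieces have at most $12B$ gaps in total. Hence all but at most $14B\leq434k!m$ gaps lie on discs with two gaps and no junction.

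Some leaf therefore has at most $434k!$ exceptional gaps between its letters. Its corner contains a subword of length at least $|U|/(435k!)>36k^2L$ which is joined by parallel arcs to a subword of a single block. By Step 3 and the hypotheses, that block is the corner of a leaf. Subwords of length $L$ determine their position in $U^{\pm1}$, so these arcs join corresponding letters of mutually inverse leaves. This is a dipole, and we have a contradiction.
\end{proof}

To deduce Theorem~\ref{thm:roots}, we show that a root has few subwords not found in $s$. We then compress it in the manner of Ziv and Lempel \cite{ZL}.

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
We may take $s$ cyclically reduced. If $v^j$ is a root then so is $v$. So it suffices to count roots $r$ which are not proper powers and have $n^{2/3}<|r|\leq n$. Fix an integer $k_0\geq1$ and let $n$ be large.

Let $W_L$ be the set of subwords of length $L$ of the periodic words $r^{\pm\infty}$ and $s^{\pm\infty}$. The sequence $|W_L|$ is non-decreasing and at most $4n$. The sum of $1/L$ over $n^{1/4}\leq L\leq n^{1/2}$ is asymptotic to $\frac14\log n$. So some $L$ in this range has
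\[
\Delta:=|W_{L+1}|-|W_L|\leq\frac{17n}{L\log n}.
\]
Form the Rauzy graph. Its vertex set is $W_L$, and each word of $W_{L+1}$ is an edge from its prefix to its suffix. Call a vertex \emph{plain} if it has exactly one incoming and one outgoing edge. At most $2\Delta$ vertices are not plain, and at most $3\Delta$ edges enter them. Put $J=(M(k_0)+1)L$. Then at most $5\Delta J=o(n)$ vertices lead to a non-plain vertex within $J$ steps. Also, at most $2n/k_0$ vertices $V$ have the property that $V^{\pm1}$ occurs more than $k_0$ times in the cyclic word $r$.

We claim that every other vertex $V_0$ occurs in $s^{\pm\infty}$. Suppose not. Let $V_0,\dots,V_J$ be the path of plain vertices from $V_0$, and let $\widetilde U$ be the word it spells. Every occurrence of a $V_i$ in the four periodic words extends to an occurrence of $\widetilde U$. In particular, no $V_i^{\pm1}$ occurs in $s$.

If $V_i=V_j$ with $i<j$, then $r^\infty$ has period $j-i<|r|$, which is impossible. If $V_i=V_j^{-1}$ with $i\leq j$, then the word spelled by $V_i,\dots,V_j$ and its inverse both begin with $V_i$. By plainness they are equal, which is also impossible. So the subwords of length $L$ of $\widetilde U^{\pm1}$ are pairwise distinct. It follows that distinct occurrences of $\widetilde U^{\pm1}$ in $r^\infty$ overlap in fewer than $L$ letters.

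Delete $L$ letters from each end of $\widetilde U$ to get $U$, of length $M(k_0)L$. The occurrences of $U^{\pm1}$ in the cyclic word $r$ are disjoint, and there are between $1$ and $k_0$ of them. Subwords of $U^{\pm1}$ of length $L$ occur only inside them. Proposition~\ref{prop:subword}, applied to a rotation of $r$, now gives $s\notin\nc r$. This proves the claim.

Thus at most $3n/k_0$ words of length $L$ occur in $r$ but not in $s^{\pm\infty}$. Cut $r$ into segments of length $h=\lfloor L/2\rfloor$ and a shorter remainder. Call a segment \emph{old} if it occurs in $s^{\pm\infty}$ or has an occurrence starting earlier in $r$, and \emph{new} otherwise. If a new segment starts at position $i$, at distance at least $L$ from the ends of $r$, then it lies in the $h$ subwords of length $L$ starting at $i-h+1,\dots,i$. Each of these is a first occurrence in $r$ and is absent from $s^{\pm\infty}$. So the new segments have total length at most $3n/k_0+O(\sqrt n)$.

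The word $r$ is determined by $|r|$, by $L$, by which segments are old and where they occur in $s^{\pm\infty}$ or earlier in $r$, and by the remaining letters. The number of roots is therefore at most
\[
n^2(3n+1)^{O(n^{3/4})}(2d)^{3n/k_0+O(\sqrt n)}.
\]
Since $k_0$ is arbitrary, this is the required bound.
\end{proof}

\section{Further directions}

Theorem~\ref{thm:real} raises the lower bound in \cite{KOO} for the growth rate of relators of residually solvable groups to the maximum, $2d-1$. The table compares the growth rates involved.

\begin{center}
\begin{tabular}{l|ccccc}
$d$ & 2 & 3 & 4 & 5 & 10\\ \hline
Partially positive & 2.414 & 4.236 & 6.162 & 8.123 & 18.055\\
Residually solvable & 3 & 5 & 7 & 9 & 19\\
Not residually solvable & 3 & 4.302 & 5.099 & 5.717 & 7.815
\end{tabular}
\end{center}

The error term for $d\geq3$ depends on Theorem~\ref{thm:roots}, which may be far from sharp.

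\begin{question}
For fixed $s\neq1$, is the number of cyclically reduced roots of $s$ of length at most $n$ bounded by a polynomial in $n$?
\end{question}

Our results do not decide residual solvability for every individual relator. For a bad word, the kernel of $F/\nc w\to H$ is non-trivial. It is perfect when $k=1$ in Theorem~\ref{thm:Linton}, and then the group is not residually solvable. In the torsion-free case, the decision problem posed in \cite{KDB} thus comes down to the following.

\begin{question}
Which bad words with $k\geq2$ give residually solvable groups?
\end{question}

\end{document}
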